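\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ta}{\mathtt{a}}
\newcommand{\tb}{\mathsf{b}}
\newcommand{\tc}{\mathsf{c}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Unbounded orbits for the Klein--Gordon equation]{Unbounded Sobolev orbits for the cubic Klein--Gordon equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

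\begin{document}

\begin{abstract}
We prove that the equation $u_{tt}-u_{xx}+mu+u^3=0$ on the circle has solutions which start arbitrarily close to the origin of $H^s\times H^{s-1}$ and are unbounded in this space. This holds for every mass $m>0$ and every $s\ge 500$, with no potential and no other external parameter. The solutions are limits of quasi-periodic ones. Near any torus of a suitable class we excite clusters of very small waves, whose harmonics make a long chain of three-wave interactions exactly resonant. The chain moves energy to higher modes, and a KAM argument shows that this motion takes place on a new torus of the same class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the cubic Klein--Gordon equation
\begin{equation}\label{kg}
u_{tt}-u_{xx}+mu+u^3=0,\qquad u=u(t,x)\in\R,\quad x\in\T:=\R/2\pi\Z,
\end{equation}
with a fixed mass $m>0$. Its solutions are global, and the energy bounds their norm in $H^1\times L^2$. We prove that high Sobolev norms can be unbounded in time, however small they are initially. The statements are in Section \ref{sec:main}.

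The difficulty in one dimension is the lack of resonances. Four-wave resonances are trivial. Those of higher order are weaker than the nonlinear frequency shifts, which detune them before they move much energy. Three-wave interactions would be strong enough, but three waves with the same direction and wavenumbers of size $N$ miss resonance by about $1/N$.

Suppose, however, that these waves travel on a background containing a harmonic $g\,e^{\ii (\sigma t+D(t-x))}$. The cubic term then couples the wavenumbers $q_1$, $q_2$ and $q_1+q_2+D$, and a suitable $\sigma$ of size $1/N$ makes this coupling exactly resonant. In optics this device is called quasi-phase-matching \cite{ABDP}. We show that \eqref{kg} produces such harmonics by itself. Each is generated by a cluster of small waves, which we call \emph{catalysts}, with wavenumbers of an intermediate size $M\ll N$. Their wavenumbers and amplitudes are the parameters of the construction, and they belong to the initial datum.

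\smallskip

The question whether Hamiltonian PDEs on compact domains have unbounded Sobolev orbits goes back to Bourgain \cite{Bou96,Bou00}, who gave examples for specially modified equations. Arbitrarily large finite growth for the cubic NLS on $\T^2$ was proved in \cite{CKSTT}, with time estimates in \cite{GK}. Unbounded orbits were then found by Hani \cite{Hani} for NLS with modified nonlinearities, by Hani--Pausader--Tzvetkov--Visciglia \cite{HPTV} on $\R\times\T^2$, and by G\'erard--Grellier \cite{GG} for the Szeg\H{o} equation. Very recently Chen constructed them for the cubic half-wave equation on $\T$, in $H^s$ with $1/2<s<3/2$ \cite{ChenHW}, and for the cubic NLS on $\T^2$ \cite{ChenNLS}. Both constructions rest on an integrable system, respectively a perturbed Szeg\H{o} equation and the one-dimensional NLS.

For wave equations on the circle, Giuliani \cite{Giu} obtained any prescribed finite growth from small data, by following a fast diffusion channel of a resonant normal form. There the degree of the nonlinearity and a convolution potential are chosen according to the desired growth. Finite growth is also known for some quasilinear equations, see \cite{MM}. For \eqref{kg} itself the available results concern stability. There are many KAM tori \cite{Pos96}. Moreover, for almost every $m$ and every $p$, solutions of size $\varepsilon$ in $H^s$, $s\ge s(p)$, remain of that size for times $\varepsilon^{-p}$ \cite{Bam,BG}; see also \cite{FM}. As far as we know, the present result is the first to give unbounded orbits for \eqref{kg}.

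Several ideas used below come from earlier work. Driving a finite system of three-wave interactions by harmonics of a background solution, one harmonic for each triad, is central in \cite{ChenNLS}. The passage from finite to unbounded growth by Baire's theorem appears in \cite{Hani,GG}, and the overall scheme is in the spirit of Anosov--Katok \cite{AK}. KAM theorems were iterated to add new modes by P\"oschel \cite{Pos02} and, without external parameters, by Bernier--Gr\'ebert--Robert \cite{BGR}.

\section{Main results}\label{sec:main}

For $s\ge1$ the equation \eqref{kg} defines a continuous flow on $H^s(\T)\times H^{s-1}(\T)$. We set
\[
\|u(t)\|_s:=\|u(t)\|_{H^s}+\|u_t(t)\|_{H^{s-1}} .
\]

\subsection*{Notations} We write $f\lesssim g$ or $f=O(g)$ if $|f|\le C|g|$, and $f\asymp g$ if $f\lesssim g\lesssim f$. The average of a function of angles is $\av{f}$. For an integer vector, $|n|:=\sum|n_a|$.

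\begin{theorem}\label{thm:main}
Let $m>0$ and $s\ge500$. For every $\delta>0$ the equation \eqref{kg} has a solution such that
\[
\|u(0)\|_s\le\delta,\qquad \limsup_{t\to+\infty}\|u(t)\|_s=+\infty .
\]
\end{theorem}

This follows at once from a more precise statement.

\begin{theorem}\label{thm:generic}
Let $m>0$ and $s\ge500$. There is a closed invariant set $\mathcal Z\subset H^s\times H^{s-1}$, containing the origin, in which real analytic quasi-periodic solutions are dense, and such that
\[
\limsup_{t\to+\infty}\|u(t)\|_s=+\infty,\qquad \liminf_{t\to+\infty}\|u(t)-u(0)\|_s=0
\]
for all data in a dense $G_\delta$ subset of $\mathcal Z$.
\end{theorem}

\noindent We add three remarks.
\begin{itemize}
\item No condition is imposed on $m$. In particular the origin is Lyapunov unstable for the masses covered by \cite{Bam,BG,FM}, and those stability estimates cannot hold for all times.
\item Theorem \ref{thm:main} holds for $u_{tt}-\Delta u+mu+u^3=0$ on every flat torus of every dimension. Take $|\xi|\,u(|\xi|t,\xi\cdot x)$, where $\xi\neq0$ is in the dual lattice and $u$ solves \eqref{kg} with mass $m/|\xi|^2$.
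\item The number $500$ is not optimized. The datum depends on $s$. We do not claim that it is $C^\infty$, and we obtain no rate of growth.
\end{itemize}

\subsection{Scheme of the proofs}
In Section \ref{sec:tori} we define a class of \emph{good tori}, which contains the origin. Theorem \ref{thm:step} states that arbitrarily close to a good torus there passes another one on which the norm becomes as large as we wish. Theorem \ref{thm:generic} follows by Baire's theorem.

Section \ref{sec:step} proves Theorem \ref{thm:step}. We choose the catalysts and the \emph{active modes}, which carry the growth, by arithmetic arguments (Section \ref{sec:modes}). A Birkhoff normal form gives the harmonics generated by the catalysts (Section \ref{sec:bnf}), and we tune their frequencies (Section \ref{sec:tuning}). The resulting resonant model has explicit nondegenerate tori with a large oscillation of the norm (Section \ref{sec:model}). These survive in the full equation for all times (Section \ref{sec:kam}). The norms are estimated in Section \ref{sec:end}.

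\section{Proof of Theorem \ref{thm:generic}}\label{sec:tori}

\subsection{Reversible structure}
We work with functions satisfying $u(x+\pi)=-u(x)$. A \emph{mode} is a pair $\alpha=(\chi_\alpha,q_\alpha)$ in $\mathcal I:=\{\pm1\}\times(2\Z+1)$. We call $\chi_\alpha$ its \emph{direction}, right if $\chi_\alpha=1$, and we set
\[
j_\alpha:=\chi_\alpha q_\alpha,\qquad \bar\alpha:=(\chi_\alpha,-q_\alpha),\qquad \lambda^0_\alpha:=\operatorname{sign}(q_\alpha)\sqrt{q_\alpha^2+m}.
\]
Writing $(u,u_t)=\sum_\alpha Z_\alpha\,(1,\ii\lambda_\alpha^0)\,e^{-\ii j_\alpha x}$, we have $\|u\|_s^2\asymp\sum|q_\alpha|^{2s}|Z_\alpha|^2$, and \eqref{kg} becomes
\begin{equation}\label{sys}
\dot Z_\alpha=\ii\lambda^0_\alpha Z_\alpha+\frac{\ii}{2\lambda^0_\alpha}\sum_{j_{\alpha_1}+j_{\alpha_2}+j_{\alpha_3}=j_\alpha}Z_{\alpha_1}Z_{\alpha_2}Z_{\alpha_3}.
\end{equation}
The nonlinear part maps $\ell^1$ into the space $\ell^1_1$ with norm $\sum|q_\alpha||Z_\alpha|$.

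We use coordinates $(\theta,y,z)$ with $d\ge0$ angles $\theta$, $y\in\mathbb C^d$ and $z\in\ell^1(\cJ)$, where $\cJ=\bar\cJ\subset\mathcal I$ has finite complement. They range in
\[
D(\sigma,\rho):=\{|\operatorname{Im}\theta_i|<\sigma_i,\ \|(y,z)\|_{\ell^1}<\rho\}.
\]
A vector $k\in\Z^d$ is also given. There are three symmetries: conjugation $(\bar\theta,\bar y,\overline{z_{\bar\alpha}})$, reversal $(-\theta,y,z_{\bar\alpha})$, and the translations $(\theta+hk,y,e^{\ii hj_\alpha}z_\alpha)$. Like \eqref{sys}, all our equations are preserved by conjugation and translations, and are reversed by the reversal. All our changes of variables commute with the three symmetries.

A \emph{monomial} is a vector field $e^{\ii\ell\cdot\theta}y^\iota z_{\alpha_1}\cdots z_{\alpha_p}\partial$, where $\partial$ is a coordinate field. Its \emph{legs} are $\alpha_1,\dots,\alpha_p$, together with $\bar\alpha$ if $\partial=\partial_{z_\alpha}$. Its \emph{momentum} $\ell\cdot k+\sum_{\rm legs}j_\alpha$ is always zero, by translation invariance. Given
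\[
\cN=\omega\cdot\partial_\theta+\ii\sum\lambda_\alpha z_\alpha\partial_{z_\alpha},\qquad\lambda_{\bar\alpha}=-\lambda_\alpha,
\]
a monomial is an eigenvector of $[\cN,\cdot]$ with eigenvalue $\ii\Delta$, where $\Delta=\ell\cdot\omega+\sum_{\rm legs}\lambda_\alpha$ is its \emph{divisor}. By reversibility, $\dot y$ contains no term depending only on $y$ and the products $z_\alpha z_{\bar\alpha}$, and all frequency corrections below are real.

Let $P_{\ell,i_1\dots i_p}$ be the symmetric Fourier--Taylor coefficients of a field $P$ in the variables $(y,z)$. We set
\[
\|P\|_{\sigma,\rho}:=\sum_{p\ge0}\rho^p\sup_{i_1,\dots,i_p}\sum_\ell e^{\sum\sigma_i|\ell_i|}\Big(|P^\theta_{\ell,i_1\dots i_p}|+\rho^{-1}|P^y_{\ell,i_1\dots i_p}|+\rho^{-1}\|P^z_{\ell,i_1\dots i_p}\|_{\ell^1_1}\Big).
\]
This norm is monotone in the moduli of the coefficients. By Cauchy's inequalities and polarization it is equivalent to the corresponding supremum norm, up to reducing $\sigma$ by a constant and $\rho$ by a constant factor. It satisfies the usual estimate
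\[
\|[P,G]\|_{\sigma-\eta,(1-\eta)\rho}\lesssim\eta^{-1}\|P\|_{\sigma,\rho}\|G\|_{\sigma,\rho}\qquad(0<\eta\le1/2).
\]

\begin{lemma}\label{lem:av}
Fix $p\in\mathbb N$ and a small $\eta>0$. Let $\Pi$ be the projection on a symmetric set of monomials with $|\Delta|\ge\gamma$, and let $\|P\|_{\sigma,\rho}\le\varepsilon$ with $\varepsilon/\gamma$ small enough. A composition of time-one flows of fields $G=\Pi G$ of norm $O(\varepsilon/\gamma)$ transforms $\cN+P$ into $\cN+P'$, where, on $D(\sigma-\eta,(1-\eta)\rho)$,
\[
\|P'-(1-\Pi)P\|\lesssim\varepsilon^2/\gamma,\qquad\|\Pi P'\|\lesssim\varepsilon(\varepsilon/\gamma)^p .
\]
Analytic dependence on parameters is preserved.
\end{lemma}

\begin{proof}
Solve $[\cN,G]=\Pi P$, so that $\|G\|\le\|\Pi P\|/\gamma$. The flow of $G$ preserves $\ell^1_1$, the domain of $\cN$. By the Lie series it transforms $\cN+P$ into $\cN+(1-\Pi)P+O(\|G\|\|P\|)$ on a slightly smaller domain. Thus $\|\Pi P\|$ is multiplied by $O(\varepsilon/\gamma)$. Repeat $p$ times.
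\end{proof}

\subsection{Good tori}
Put $\mu_\alpha:=\lambda_\alpha-q_\alpha$. A \emph{null leg} is a pair $(\chi,q)\in\{\pm1\}\times\Z$, to which we assign $j=\chi q$, $\lambda=q$ and $\mu=0$. The \emph{Melnikov divisors} of $\cN$ are, for $\ell\ne0$, the numbers
\[
\ell\cdot\omega+h\quad(h\in\Z),\qquad\quad \ell\cdot\omega+\lambda_\alpha+\lambda_\beta\quad(\ell\cdot k+j_\alpha+j_\beta=0),
\]
where $\alpha\in\cJ$, and $\beta$ is in $\cJ$ or null. Null legs with $q=0$ give the first Melnikov conditions.

\begin{definition}
A \emph{chart} is an analytic local diffeomorphism $\Psi\colon D(\sigma,\rho)\to\ell^1(\mathcal I)$, commuting with the symmetries, such that $\Psi-z$ is bounded in $\ell^1_1$. It is \emph{good} if it transforms \eqref{sys} into $\cN+y\cdot\partial_\theta+P$, where $P$ has finite norm and vanishes to second order at $(y,z)=0$, and if
\begin{itemize}
\item[(G1)] $0<\inf_\alpha q_\alpha\mu_\alpha\le\sup_\alpha q_\alpha\mu_\alpha<\infty$;
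\item[(G2)] all Melnikov divisors satisfy $|\Delta|\ge\gamma|\ell|^{-\tau}$, for some $\gamma,\tau>0$.
\end{itemize}
The set $\Psi(\T^d,0,0)$ is then a \emph{good torus}.
\end{definition}

The origin is a good torus, with $d=0$. Every orbit on a good torus is dense in it, and is real analytic in $(t,x)$ because $\Psi$ commutes with translations. By (G1), a divisor with $\ell=0$ and exactly two legs has modulus at least $2$, unless the legs are conjugate.

In any chart we write $u:=\sum_\alpha\Psi_\alpha$ for the value of the solution at $x=0$. If $X$ is the vector field in the chart and $T$ generates the translations, then
\begin{equation}\label{phys}
X^2u-T^2u+mu+u^3=0 .
\end{equation}
Let $U(\theta):=u(\theta,0,0)$, and let $u_{\alpha_1\dots\alpha_p}(\theta)$ be the coefficient of $z_{\alpha_1}\cdots z_{\alpha_p}$ in $u$. It contains only harmonics for which $\ell\cdot k+p$ is odd. We refer to this fact as \emph{parity}. With $D=-\ii\partial_\theta$, put
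\[
\cL(\lambda,j):=-(\lambda+\omega\cdot D)^2+(j+k\cdot D)^2+m+3U^2,\qquad \bar m:=m+3\av{U^2}.
\]
In a good chart
\[
\cL(\lambda_\alpha,j_\alpha)u_\alpha=0,\qquad u_\alpha=1+O(1/q_\alpha).
\]
The estimate holds because $\Psi-z$ is bounded in $\ell_1^1$ and conserves momentum. Here and below, functions of the angles are estimated on a complex strip, which may shrink finitely many times.

\begin{lemma}\label{lem:asy}
In a good chart, for each $B\in\mathbb N$ and each direction $\chi$, there is an odd polynomial in $1/q$ of the form $E(q)=\bar m/(2q)+\dots$ such that $\mu_{(\chi,q)}=E(q)+O(q^{-B-1})$.
\end{lemma}

\begin{proof}
Let $f=u_\alpha/\av{u_\alpha}$, $D_\pm=(\omega\pm\chi k)\cdot D$ and $F=(m+3U^2)f-(\mu+D_-)(\mu+D_+)f$. The equation for $u_\alpha$ reads $(\mu+D_-)f=F/(2q)$, that is
\begin{equation}\label{wkb}
\mu=\frac{\av F}{2q},\qquad f=1+D_-^{-1}\Big(\frac F{2q}-\mu f\Big).
\end{equation}
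The inverse exists on functions of zero average, by (G2). Each substitution of \eqref{wkb} into itself gains a power of $1/q$. Since $\mu$ is odd in $q$, we may keep only the odd part of the expansion.
\end{proof}

We record a consequence. Let $x_1+x_2+x_3+x_4=0$ and let $p$ be odd. Then $\sum x_i^{-p}$ is divisible by $(x_1+x_2)(x_1+x_3)(x_1+x_4)$, and for $p=1$ the quotient is $1/(x_1x_2x_3x_4)$. The three factors add up to $2x_1$. Hence, if the $x_i$ are integers of a common large size $|x_i|\asymp Q$ and no two are opposite,
\begin{equation}\label{four}
\Big|\sum_{i=1}^4E(x_i)\Big|\gtrsim Q^{-3}.
\end{equation}

\subsection{Reduction to one step}

\begin{theorem}\label{thm:step}
Let $s\ge500$, let $\Psi$ be a good chart and let $\delta,K>0$. There is a good chart $\widetilde\Psi$ such that
\[
\|\widetilde\Psi(0)-\Psi(0)\|_s\le\delta,\qquad\max_\theta\|\widetilde\Psi(\theta,0,0)\|_s>K .
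\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $\mathcal Z$ be the closure of the union of all good tori. Consider the closure of the union of those on which the norm exceeds $K$ somewhere. It is invariant, and by Theorem \ref{thm:step} it meets every good torus. So it equals $\mathcal Z$. Therefore $\{\sup_{t\ge0}\|u(t)\|_s>K\}$ is open and dense in $\mathcal Z$. So is the set where $\|u(t)-u(0)\|_s<1/K$ for some $t>K$, since it contains all good tori. Intersect these sets over $K\in\mathbb N$ and apply Baire's theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:step}}\label{sec:step}

We fix the good chart $\Psi$ and an integer $L\ge2$, which will determine the growth. Then we fix an odd integer $r\ge10^4$, large enough for Lemma \ref{lem:arith} with $B=\lceil2s+4\rceil$, and such that
\begin{equation}\label{rchoice}
2\Gamma(Lr+1)\ne1 .
\end{equation}
The number $\Gamma$ depends only on $\Psi$ and is defined in Lemma \ref{lem:twist}. The large parameter is $M$, which tends to infinity along a sequence, and
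\[
A:=M^{-s-1},\qquad N:=A^{-r/200}\ge A^{-50}.
\]
We call a term \emph{negligible} if, for any prescribed $R$, it is $O(N^{-R})$ once the orders of truncation are large enough. These orders do not depend on $M$. Harmonics with $|\ell|>\log^2M$ are negligible by analyticity. Implicit constants may depend on the orders of truncation, but the displayed exponents do not.

\subsection{Choice of the modes}\label{sec:modes}
For $\kappa\in(\R\setminus0)^r$ and nonempty $S\subset\{1,\dots,r\}$ define $t_S=1$ if $|S|=1$, and otherwise
\begin{equation}\label{tree}
\bar m\Big(\sum_{a\in S}\kappa_a\sum_{a\in S}\kappa_a^{-1}-1\Big)\,t_S=\sum_{S=S_1\sqcup S_2\sqcup S_3}t_{S_1}t_{S_2}t_{S_3}.
\end{equation}
The sum is over ordered partitions into nonempty sets. The number $t_{\{1,\dots,r\}}$ will be the strength of the harmonic generated by a cluster. The following computation is of the kind used for threshold amplitudes by Brown \cite{Brown} and Voloshin \cite{Vol}.

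\begin{lemma}\label{lem:tree}
The rational function $t_{\{1,\dots,r\}}$ is regular and nonzero at $\kappa^\circ=(1,\dots,1,-\frac1{r-1})$.
\end{lemma}

\begin{proof}
By scaling we may take $\bar m=1$. Let $\varpi=-\frac12(r-1+\frac1{r-1})$, so that $2\varpi\notin\Z$. If $S$ contains $p$ of the first $r-1$ indices, the bracket in \eqref{tree} is $p^2-1$ when $r\notin S$, and $p(p+2\varpi)$ when $r\in S$. The exponential generating functions $f(z)$ and $g(z)$ of these two families solve
\[
((z\partial_z)^2-1)f=f^3,\qquad z\partial_z(z\partial_z+2\varpi)g=3f^2g,
\]
with $f=z+\dots$ and $g=1+\dots$. Put $x=z^2/8$. Then $f=z/(1-x)$, and $g=\sum g_px^p$ with $p(p+\varpi)g_p=6\sum_{i<p}(p-i)g_i$. Induction gives
\[
g_p=\frac{6(2p+\varpi)}{(1+\varpi)(2+\varpi)}\ne0\qquad(p\ge1).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:arith}
Given $B$, the following holds for all large $r$. If $\sum_{a=1}^r\kappa_a^{-1}=0$, there are odd integers $q_a=q_a(M)$ with $q_a/M\to\kappa_a$ and $|\sum_a\mu_{(1,q_a)}|\le M^{-B}$ for large $M$.
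\end{lemma}

\begin{proof}
We use the method of Davenport--Heilbronn \cite{DH}. Fix a small $\eta>0$. Let the $q_a$ be independent and uniform among the odd integers with $|q_a/M-\kappa_a|\le\eta$. Let $\varphi_a(t)$ be the characteristic function of $ME(q_a)$. It converges to that of $\bar m/(2x)$, where $x$ is uniform on $[\kappa_a-\eta,\kappa_a+\eta]$.

Van der Corput's estimate \cite[Theorem 2.9]{GrK} states the following. If $p\ge3$ and $|f^{(i)}|\asymp FM^{-i}$ for $1\le i\le p$ on an interval of length at most $M$, then
\[
\sum e^{2\pi\ii f}\lesssim M(FM^{-p})^{1/(2^p-2)}+M/F .
\]
With $p=B+1$ it gives $\varphi_a(t)\lesssim M^{-c}+1/|t|$ for $1\le|t|\lesssim M^B$, where $c>0$ depends only on $B$. Take $r>B/c$.

Let $\phi$ be a real Schwartz function with $\hat\phi$ compactly supported, $\phi\le0$ outside $[-1,1]$ and $\int\phi>0$. Then
\[
M^B\,\mathbb E\,\phi\Big(M^{B+1}\sum E(q_a)\Big)=\frac1{2\pi}\int\hat\phi(t/M^B)\prod_a\varphi_a(t)\,dt
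\]
converges to $\int\phi$ times the density at $0$ of the limiting sum. That density is positive, because $0$ is interior to its support. So $|\sum E(q_a)|\le M^{-B-1}$ for some choice of the $q_a$. Finally let $\eta\to0$ slowly.
\end{proof}

\subsubsection*{The catalysts} The set $\cC$ consists of $L$ clusters $\cC_1,\dots,\cC_L$ of $r$ right-moving modes each, and of one left-moving mode $*$. The latter is needed only in Lemma \ref{lem:trans}. We first choose $(\kappa_a)_{a\in\cC}$, close to $\kappa^\circ$ on each cluster, with $\sum_{\cC_l}\kappa_a^{-1}=0$ and with the remaining free coordinates algebraically independent over $\mathbb Q$. By the two lemmas, $t_{\cC_l}\ne0$ and we can take
\[
q_a/M\to\kappa_a,\qquad\Big|\sum_{a\in\cC_l}\mu_a\Big|\le M^{-B}=o(A^2/M).
\]
Let $\mathbf 1_l\in\Z^\cC$ be the indicator of $\cC_l$, and let $\Lambda$ be the lattice generated by these vectors. For $n\in\Z^\cC$ put $Q(n)=\sum n_a\kappa_a$ and $Q'(n)=\sum n_a/\kappa_a$. Then
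\begin{equation}\label{generic}
Q(n)=0\iff n=0,\qquad Q'(n)=0\iff n\in\Lambda,\qquad Q(n)Q'(n)=1\iff|n|=1 .
\end{equation}
Indeed, any such relation holds identically in $\kappa$. The $1/\kappa_a$ are pairwise non-proportional linear forms on the space defined by the constraints, so it suffices to compare poles.

\subsubsection*{The active modes} The set $\cA=\{b,c_0,\dots,c_L\}$ consists of right-moving modes with
\[
|q_b-N|,\ |q_{c_0}-\pi N|\le N^{3/4},\qquad q_{c_l}=q_{c_{l-1}}+q_b+\sum_{a\in\cC_l}q_a .
\]
All these integers are odd if $q_b$ and $q_{c_0}$ are, because $r$ is odd. For $a\in\cA$ we have $q_a/N\to p_a$, where $p_b=1$ and $p_{c_l}=\pi+l$. Let $\cR\subset\Z^\cC\times\Z^\cA$ be the lattice generated by the vectors
\[
(\mathbf 1_l,\ e_b+e_{c_{l-1}}-e_{c_l}),\qquad 1\le l\le L .
\]
These will be the resonances. Note that $v\cdot p=0$ if and only if $(n,v)\in\cR$ for some $n$.

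For $v\in\Z^\cA\setminus0$ put $P=\sum v_aq_a$ and $P'=\sum v_a/q_a$. Since $\pi$ is transcendental, comparing poles shows that $P'\asymp1/N$, and that $PP'\to1$ only if $|v|=1$. Also $P\asymp N$ if $v\cdot p\neq0$, and $P\asymp M$ otherwise.

\begin{lemma}\label{lem:act}
We can choose $q_b,q_{c_0}$ so that, for every fixed $v\ne0$ with $|v|\neq2$, the roots of $X^2+PX+P/P'$ satisfy
\[
\operatorname{dist}(X_i,\Z)\gtrsim1,\qquad X_1-X_2\asymp|PN|^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $v\cdot p\ne0$. The limits of $X_i/N$ are the values at $(1,\pi)$ of algebraic functions of $(p_b,p_{c_0})$, homogeneous of degree one. Suppose that they coincide, or that one of them has rational gradient there. By Euler's identity and transcendence, both are then rational linear forms. They satisfy
\[
X_1+X_2=-\sum v_ap_a,\qquad X_1^{-1}+X_2^{-1}=-\sum v_a/p_a .
\]
If the forms are not proportional, the poles show that $v$ has exactly two nonzero entries, with $v_a=1/v_a$. If they are proportional, $v$ has one nonzero entry and $v_a^2-4$ is a square. In both cases $|v|=2$, which is excluded. So the limits are distinct and, if they are real, some partial derivative of each $X_i$ converges to an irrational number, uniformly in the box of admissible $(q_b,q_{c_0})$.

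Let $v\cdot p=0$. Then $X_i\sim\pm\sqrt{-P/P'}$, and some partial derivative of $X_i$ has size $\sqrt{M/N}$ and is asymptotically constant in the box.

In both cases each real root is asymptotically equidistributed modulo $1$. Choose numbers $\eta_v>0$ with $\sum\eta_v<1/10$. For any finite family of vectors $v$, half of the box satisfies all the conditions $\operatorname{dist}(X_i,\Z)\ge\eta_v$ when $M$ is large. A diagonal argument concludes.
\end{proof}

\subsubsection*{Divisors} Fix $(n,v)$. We consider divisors of zero momentum of the form
\begin{equation}\label{div}
\Delta=\ell\cdot\omega+\sum_{a\in\cC}n_a\lambda_a+\sum_{a\in\cA}v_a\lambda_a+\sum_{\alpha\ \rm free}\lambda_\alpha,\qquad|\ell|\le\log^2M .
\end{equation}
There are at most two \emph{free} legs, and one of them may be null. All bounds are uniform in the free legs. We say that $\Delta$ is \emph{balanced} if $\ell=0$ and, in each direction, the numbers $q$ of all the legs add up to zero. In that case $\Delta=n\cdot\mu+v\cdot\mu+\sum_{\rm free}\mu_\alpha$.

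\begin{lemma}\label{lem:div}
{\rm(a)} If $\ell\ne0$, then $\Delta\gtrsim|\ell|^{-\tau}$.

{\rm(b)} If $\ell=0$ and $(n,v)\notin\cR$, then $\Delta\gtrsim M^{-1/2}$ or $\Delta$ is balanced.

{\rm(c)} Let $\ell=0$, $v=0$, $n\ne0$, and let the free legs belong to $\cJ\setminus(\cC\cup\bar\cC)$. Then $\Delta\gtrsim1/M$, unless $\Delta$ is balanced, has two free legs, and all its legs have the same direction. If $|n|\le3$, then $\Delta\gtrsim M^{-3}$ in all cases.
\end{lemma}

\begin{proof}
Let $Q_\pm$ be the sum of the $n_aq_a$ and $v_aq_a$ in direction $\pm$. By \eqref{generic}, each of $Q_\pm$ is zero or $\gtrsim M$, and both vanish only if $(n,v)\in\cR$. Call a non-null free leg \emph{low} if $|q|<M^{1/2}$. All other legs have $\mu=O(M^{-1/2})$. We may assume $|\Delta|\le1$. Since the momentum vanishes, the sum of the $q$ in each direction is then $O(\log^2M)$. So $Q_\chi=0$ unless there is a free leg of direction $\chi$ which is not low.

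Up to $O(M^{-1/2})$, we obtain the following. With no low leg, $\Delta$ is $\ell\cdot\omega$ plus an integer. With one low leg $\beta$, it is $\ell\cdot\omega+\lambda_\beta\pm(\ell\cdot k+j_\beta)$. With two, it is $\ell\cdot\omega+\lambda_\alpha+\lambda_\beta$ with $\ell\cdot k+j_\alpha+j_\beta=0$. Thus (a) follows from (G2).

In (b) two low legs are impossible. With one low leg $\beta$, the other free leg has $q\gtrsim M$, so $\Delta=\lambda_\beta\pm q_\beta+O(1/M)\gtrsim M^{-1/2}$ by (G1). With none, either the integer is nonzero or $\Delta$ is balanced.

In (c) we may assume that $\Delta$ is balanced, so there is a free leg. If there is exactly one, $2M\Delta/\bar m\to Q'(n)-1/Q(n)$. This is nonzero by \eqref{generic}, because the leg is not a catalyst. If there are two of opposite directions, the left-moving legs contribute $(n_*-1/n_*)/\kappa_*$ with $|n_*|\ge2$. The right-moving legs contribute a rational function of the other $\kappa_a$, so the limit is again nonzero. In the remaining case, $|n|\le3$ forces $|n|=2$, as all $q$ are odd. If $\Delta=o(1/M)$, both free legs have size $M$, and \eqref{four} applies.
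\end{proof}

All later corrections to the frequencies are $O(A^2)$, so these bounds persist.

\subsection{Birkhoff normal form}\label{sec:bnf}
Split $z=(w,\zeta)$, where $w$ collects the modes in $\cC\cup\bar\cC$, and put $I_a=w_aw_{\bar a}$ for $a\in\cC$.

\begin{proposition}\label{prop:bnf}
There is a chart $\Psi_1$ of radius $M^{-7}$, tangent to $\Psi$ along the torus, in which the field differs from $\cN$ by a field of norm at most $1$. Up to negligible terms and terms $O(\zeta^2)$, it is
\begin{equation}\label{nf1}
\dot\theta=\omega+y,\quad\dot y=0,\quad\dot w_a=\ii\lambda_a(y,I)w_a,\quad\dot\zeta_\alpha=\ii\lambda_\alpha(y,I)\zeta_\alpha+(\mathcal B\zeta)_\alpha,
\end{equation}
where $\mathcal B$ vanishes to order four in $w$. Moreover:
\begin{itemize}
\item[(i)] $\Psi_1|_{\zeta=0}$ is analytic and $O(1)$ on a domain independent of $M$;
\item[(ii)] at $\zeta=0$, $\partial_\zeta\Psi_1-\mathrm{Id}=O(M^6)$ as an operator from $\ell^1$ to $\ell^1_1$;
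\item[(iii)] $u_{a\alpha}=O(1)$ for $a\in\cC\cup\bar\cC$ and all $\alpha$, and $\partial_y\lambda_\alpha(0)=O(1/q_\alpha)$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1.} We seek an invariant manifold $W(\theta,y,w)=(\theta,y,w,0)+h$, with $h$ of order at least two in $(y,w)$, carrying the first three equations of \eqref{nf1}. Put $F=\ii\sum(\lambda_a(y,I)-\lambda_a)w_a\partial_{w_a}$. The invariance equation is
\[
[\cN,h]-h^y\cdot\partial_\theta+F=P\circ W-y\cdot\partial_\theta h-Dh\cdot F .
\]
We solve it degree by degree, up to a large order, dropping the harmonics $|\ell|>\log^2M$. At each degree the right side is known. We claim that the coefficients of $h$ are $O(1)$ in $\ell^1$ and that those of $F$ are $O(1/M)$.

By induction the right side is $O(1)$. Its terms with $\ell\ne0$ are handled by Lemma \ref{lem:div}(a). A term with $\ell=0$ and a component $\partial_{z_\alpha}$ has $q_\alpha\asymp M$, and its coefficient is $O(1/M)$. Indeed $P$ takes values in $\ell^1_1$, the term $\partial_\theta h$ has zero average, and $F=O(1/M)$. If $\alpha$ is not a catalyst, the divisor is $\gtrsim1/M$ by Lemma \ref{lem:div}(c), so the quotient is $O(1)$.

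All remaining terms have $\ell=0$ and no free leg, hence $n=0$ by \eqref{generic}. Those along $\partial_w$ define $F$, those along $\partial_\theta$ are cancelled by $h^y$, and those along $\partial_y$ vanish by reversibility. This proves the claim.

\emph{Step 2.} In the coordinates $(\theta,y,w,\zeta)\mapsto W(\theta,y,w)+\zeta$, the field is $\cN+y\cdot\partial_\theta$ plus terms of second order, of norm $O(M)$ on a fixed domain. Apply Lemma \ref{lem:av} at radius $M^{-6}$, with $\varepsilon\asymp M^{-5}$, to all monomials linear in $\zeta$ with $|\Delta|\ge M^{-4}$. This fixes $\{\zeta=0\}$ pointwise, and gives (i) and (ii). At radius $M^{-7}$ the monomials of large degree are negligible. By Lemma \ref{lem:div}, the other surviving monomials linear in $\zeta$ are diagonal, or have two free legs and $|n|\ge4$. This is \eqref{nf1}.

The coefficient of $w_a\zeta_\alpha$ in the transformation comes from those of $P$ by at most two divisions. The divisors have $\ell\neq0$ or modulus at least $2$, since three odd numbers cannot add up to zero. So it is $O(1)$. The diagonal terms $y_iz_\alpha\partial_{z_\alpha}$ of $P$ are never changed. This gives (iii).
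\end{proof}

The next lemma says that a catalyst acts on the other modes as a change of mass. Let $d_\alpha$ be the minimum of $M$ and of the numbers $|q_\alpha-q_a|$, over the $a\in\cC\cup\bar\cC$, $a\ne\alpha$, with the same direction as $\alpha$. Note that $q_\alpha d_\alpha\gtrsim M$.

\begin{lemma}\label{lem:twist}
There are numbers $\Gamma$ and $\Gamma_\alpha=3\Gamma/q_\alpha+O(q_\alpha^{-2})$, depending only on $\Psi$, such that for $a\in\cC$, $\alpha\in\cJ\setminus\bar\cC$ and $|y|+|I|\lesssim A^2$,
\begin{equation}\label{twist}
\partial_{I_a}\lambda_\alpha=\Gamma_\alpha-\frac{3\delta_{a\alpha}}{2q_a}+O\Big(\frac1{q_\alpha d_\alpha}\Big),\qquad\partial_y\lambda_\alpha=O\Big(\frac1{q_\alpha}\Big).
\end{equation}
\end{lemma}

\begin{proof}
By Cauchy's inequalities it suffices to consider $y=I=0$. We compare Taylor coefficients in \eqref{phys}, in the chart $\Psi_1$, modulo negligible terms.

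First, $\cL(0,0)$ is invertible, with a loss of strip, on even functions whose harmonics have $\ell\cdot k$ odd. Indeed, in the chart $\Psi$ this linear problem reads
\[
\omega\cdot\partial\,\delta\theta=\delta y+f^\theta,\qquad\omega\cdot\partial\,\delta y=f^y,\qquad(\omega\cdot\partial-\ii\lambda_\alpha)\delta z_\alpha=f^\alpha,
\]
with $\delta\theta$ and $f^y$ odd, and (G2) gives a unique solution. Put $\dot U=-\cL(0,0)^{-1}U$. From $\cL(0,0)u_{a\bar a}=-6U|u_a|^2$ we get $u_{a\bar a}=6\dot U+O(1/M)$.

Second, for $\alpha\neq\bar a$ both $u_{a\alpha}$ and $\cL(\lambda_a+\lambda_\alpha,j_a+j_\alpha)u_{a\alpha}$ are $O(1)$. By parity only harmonics $\ell\ne0$ occur. The symbol of the differential part is, up to sign, the product of
\[
\ell\cdot\omega+\lambda_\alpha-\chi_a(\ell\cdot k+j_\alpha)+\mu_a\qquad\text{and}\qquad2q_a+(1+\chi_a\chi_\alpha)q_\alpha+O(|\ell|).
\]
The first factor is a Melnikov divisor plus $O(1/M)$. Hence $u_{a\alpha}=O(1/d_\alpha)$. Likewise $u_{\bar a\alpha}=O(1/d_\alpha)$ for $\alpha\ne a$.

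Third, $K_\alpha:=\av{\overline{u_\alpha}(\lambda_\alpha+\omega\cdot D)u_\alpha}=q_\alpha+O(1)$ never vanishes. To see this, consider the solutions of the linearized equation along the torus given by the columns of $D\Psi$. Their symplectic products are constant in time. By (G1) and (G2), the solution with index $\alpha$ therefore has zero product with all of them except the one with index $\bar\alpha$. Since $D\Psi$ is onto, this last product is nonzero, and it is a multiple of $K_\alpha$.

For $\alpha\ne a$, the coefficient of $w_aw_{\bar a}z_\alpha$ in \eqref{phys} gives
\begin{multline*}
\cL(\lambda_\alpha,j_\alpha)u_{a\bar a\alpha}-2\,\partial_{I_a}\lambda_\alpha\,(\lambda_\alpha+\omega\cdot D)u_\alpha+6|u_a|^2u_\alpha\\+6U(u_{a\bar a}u_\alpha+u_{a\alpha}u_{\bar a}+u_{\bar a\alpha}u_a)=0 .
\end{multline*}
For $\alpha=a$ the first $6$ becomes $3$ and the last summand is absent. Multiply by $\overline{u_\alpha}$ and average. The first term drops out, and we obtain \eqref{twist} with
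\[
\Gamma_\alpha=3K_\alpha^{-1}\av{(1+6U\dot U)|u_\alpha|^2},\qquad\Gamma=\av{1+6U\dot U}.\qedhere
\]
\end{proof}

We pass to polar coordinates $w_a=\sqrt{I_a}\,e^{\ii\phi_a}$, and put $\vartheta=(\theta,\phi)$ and $\Phi_l=\mathbf 1_l\cdot\phi$. Let $U'(\vartheta;y,I)$ be the restriction of $u$ to $\zeta=0$.

\begin{lemma}\label{lem:harm}
If $|y|+|I|\lesssim A^2$, then $\av{U'e^{-\ii\Phi_l}}=(t_{\cC_l}+o(1))\prod_{a\in\cC_l}\sqrt{I_a}$.
\end{lemma}

\begin{proof}
For $S\subset\cC_l$ let $u_S$ be the coefficient of $\prod_{S}w_a$ in $u$. By Proposition \ref{prop:bnf}(i), it is $O(1)$ and it suffices to show that $\av{u_S}\to t_S$. Writing $\lambda_S,q_S$ for sums over $S$, equation \eqref{phys} gives
\[
\cL(\lambda_S,q_S)u_S+3U\sum_{S=S_1\sqcup S_2}u_{S_1}u_{S_2}+\sum_{S=S_1\sqcup S_2\sqcup S_3}u_{S_1}u_{S_2}u_{S_3}=0
\]
up to negligible terms. For $0<|\ell|\le\log^2M$ the symbol of the differential part is $\gtrsim M|\ell|^{-\tau}$. Hence $u_S=\av{u_S}+O(1/M)$. Now average the equation. Since $\av U=0$ and $\lambda_S^2-q_S^2\to\bar m\sum_S\kappa_a\sum_S\kappa_a^{-1}$, we recover \eqref{tree} in the limit.
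\end{proof}

\subsection{Tuning of the resonances}\label{sec:tuning}
Put $G_l:=\sqrt{l(L+1-l)}$. Let $\mathcal X$ be the set of $x\in(0,\infty)^\cC$ such that, for $1\le l\le L$,
\begin{equation}\label{X}
\sum_{a\in\cC_l}\frac{x_a}{\kappa_a}=0,\qquad3|t_{\cC_l}|\prod_{a\in\cC_l}\sqrt{x_a}=G_l\sqrt{p_{c_{l-1}}p_{c_l}} .
\end{equation}
On each cluster this is a nonempty, connected, strictly convex analytic hypersurface in the hyperplane given by the first equation. So the function $\sum n_ax_a/\kappa_a$ is constant on $\mathcal X$ only if $n\in\Lambda$.

\begin{lemma}\label{lem:tune}
After passing to a subsequence, there is $x^0\in\mathcal X$ with the following property. For each $n\notin\Lambda$ there is $c>0$ such that, for large $M$ and on the complex ball $|y|+|I-A^2x^0|\le cA^2$, the quantities
\[
n\cdot\mu+\mu_\alpha,\qquad n\cdot\mu+\mu_\alpha+\mu_\beta,
\]
computed from $\lambda(y,I)$, have modulus at least $cA^2/M$. Here $\alpha,\beta\notin\cC\cup\bar\cC$, and the second quantity is a balanced divisor with all legs in one direction.
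\end{lemma}

\begin{proof}
Call such a quantity \emph{critical} if its modulus at $y=I=0$ is at most $M^{-4}$. Only these matter, and by \eqref{generic} their free legs have size $M$. For each $n$ there are boundedly many. Indeed, by Lemma \ref{lem:asy} the quantity is, up to $o(M^{-4})$, a rational function $f(q_\alpha)$ of bounded degree with $M^2|f'|+M^3|f''|\gtrsim1$ in this range.

The free legs of a critical quantity have $d_\alpha\to\infty$. Suppose instead that $\alpha$ stays at a bounded distance from $a\in\cC\cup\bar\cC$, and put $n'=n+e_a$, with $e_{\bar a}=-e_a$. For the first type we get $Q'(n')=0$, so $n'\in\Lambda$, and the quantity is $\mu_\alpha-\mu_a+O(M^{-B})\asymp M^{-2}$. For the second type we get $Q(n')Q'(n')=1$, so $|n|\le2$ and Lemma \ref{lem:div}(c) applies. Neither is critical.

We can now use \eqref{twist}. The terms containing $\Gamma$ cancel to leading order, because the sum of $1/q$ over all the legs is $o(1/M)$. So at $I=A^2x$ a critical quantity equals
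\[
\frac{A^2}M\Big(\eta_M-\frac32\sum_a\frac{n_ax_a}{\kappa_a}+o(1)\Big)+O\Big(\frac{|y|}M\Big),
\]
with $\eta_M$ independent of $x$. Along a diagonal subsequence, each of these countably many sequences $\eta_M$ has a limit in $[-\infty,\infty]$. Choose $x^0\in\mathcal X$ outside the corresponding hyperplanes.
\end{proof}

\subsubsection*{Reduction of $\mathcal B$} Regard $(y,I)$ as a parameter in the ball of Lemma \ref{lem:tune}, with $c$ suitable for all $n$ up to a large order. Use the wide strip $|\operatorname{Im}\phi_a|<\frac1{10}\log(1/A)$. There
\[
\mathcal B=O\big((M^7A^{9/10})^4\big)=O(A^3).
\]
By Lemmas \ref{lem:div} and \ref{lem:tune}, we can apply Lemma \ref{lem:av} to the linear equation for $\zeta$ in \eqref{nf1}, with $\gamma=A^2/M^2$. On the strip of half this width, harmonics with large $|n|$ are negligible. The only non-diagonal terms left have $\ell=0$ and $n\in\Lambda\setminus0$. They have $|n|\ge r$, so on the half strip their norm is
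\begin{equation}\label{left}
O(A^{r/20})=O(N^{-10}).
\end{equation}
The diagonal changes by $O(A^3/q_\alpha)$. We keep the name $\lambda_\alpha(y,I)$; the estimates \eqref{twist} and Lemma \ref{lem:tune} remain valid. We write $\omega'=(\omega+y,(\lambda_a)_{a\in\cC})$ and $k'=(k,(j_a)_{a\in\cC})$ for the frequency and the wave vector of $\vartheta$.

The new right-moving frequencies still have an expansion:
\begin{equation}\label{asy2}
\mu_{(1,q)}=\frac{\bar m'}{2q}+\sum_{p\ge3\ \rm odd}\frac{E_p}{q^p}+O(N^{-5})\qquad\text{for }|q|\ge M^{10}.
\end{equation}
Here $\bar m'=m+3\av{U'^2}$, the sum is finite, and $E_p=O(M^{3p})$. To prove this, note that $u_\alpha=1+o(1)$ on the wide strip, by Proposition \ref{prop:bnf}(ii). So its harmonics with $|n|\ge r$ are $O(N^{-20})$ on a fixed strip, as are the terms left in the equation. On the other nonzero harmonics with $|\ell|\le\log^2M$, we have $(\ell,n)\cdot(\omega'-k')\gtrsim1/M$ by (G2) and \eqref{generic}. We iterate \eqref{wkb}, projected on these harmonics, with $U',\omega',k'$ in place of $U,\omega,k$. Each substitution gains a factor $M^3/q$, and \eqref{asy2} follows.

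\subsubsection*{Exact resonance} We take $y=0$ and impose
\begin{equation}\label{res}
\sum_{a\in\cC_l}\lambda_a+\lambda_b+\lambda_{c_{l-1}}-\lambda_{c_l}=0,\qquad1\le l\le L .
\end{equation}
The integer parts cancel. By \eqref{twist}, at $I=A^2x$ the left side is
\[
-\frac{3A^2}{2M}\Big(\sum_{a\in\cC_l}\frac{x_a}{\kappa_a}+o(1)\Big),
\]
uniformly in a complex ball around $x^0$. So \eqref{res} has a real solution $I^0=A^2(x^0+o(1))$.

\begin{lemma}\label{lem:nonres}
At $(0,I^0)$, consider a divisor \eqref{div} whose free legs are in $\cJ$ and are not catalysts, active modes or their conjugates. Then $\Delta\gtrsim N^{-3}$, unless $\Delta$ is \emph{resonant}: $\ell=0$, $(n,v)\in\cR$, and the free legs are absent or conjugate.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:div} we may assume that $(n,v)\notin\cR$ and that $\Delta$ is balanced. By \eqref{res} we may change $(n,v)$ by an element of $\cR$.

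Let $n\notin\Lambda$. If $v\cdot p=0$, we reduce to $v=0$ and use Lemmas \ref{lem:div}(c) and \ref{lem:tune}. Otherwise some free leg has $q\gtrsim N$. Up to $O(1/N)$, $\Delta$ is then $n\cdot\mu$ or $n\cdot\mu+\mu_\alpha$, and so $\Delta\gtrsim A^2/M$.

Let $n\in\Lambda$. We reduce to $n=0$ and $v\ne0$, and all the legs are right-moving. A single free leg has $q=-P$ and forces $|v|\ne1$. Then $\Delta\asymp P'-1/P\gtrsim1/N$. For two free legs, with $x+x'=-P$, we have
\begin{equation}\label{quad}
\frac1x+\frac1{x'}+P'=-\frac{P'(x-X_1)(x-X_2)}{xx'} .
\end{equation}
We may assume $\Delta=o(1/N)$. If $|x|$ or $|x'|$ is less than $M^{10}$, then (G1) and Lemma \ref{lem:asy} give $\Delta\gtrsim M^{-19}$. So \eqref{asy2} applies, and it forces $x\asymp x'\asymp|PN|^{1/2}$. If $|v|=2$, we conclude by \eqref{four}, which holds equally for the expansion \eqref{asy2}. Otherwise, by Lemma \ref{lem:act}, the expression \eqref{quad} is $\gtrsim N^{-1}|PN|^{-1/2}$. The terms with $p\ge3$ in \eqref{asy2} contribute only $O(M^9P^{-1}N^{-2})$.
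\end{proof}

By \eqref{twist}, the matrix $(\partial_{I_{a'}}\lambda_a)$ equals $\frac3{2q_a}(2\Gamma-\delta_{aa'}+O(1/M))$. It is invertible by \eqref{rchoice}. So we can replace $(y,I)$ by the coordinate $Y=\omega'(y,I)-\omega'(0,I^0)$. At fixed $y$, inversion gives
\[
\partial_{Y_a}\sum_{a'}I_{a'}=\frac{2q_a}{3(2\Gamma|\cC|-1)}+O(1).
\]
The normal frequencies therefore satisfy, for $i\le d$ and $a\in\cC$,
\begin{equation}\label{grad}
\nabla_Y\lambda_\alpha=O(M/q_\alpha),\qquad\partial_{Y_i}\lambda_\alpha=O(1),\qquad\partial_{Y_a}\lambda_\alpha=\varrho_\alpha q_a+O(1),
\end{equation}
with numbers $\varrho_\alpha=O(1/q_\alpha)$ independent of $a$.

From now on $z_\cA$ denotes the modes in $\cA\cup\bar\cA$, $\zeta$ denotes the other normal modes, and $\omega'$ is the frequency at $Y=0$.

\begin{proposition}\label{prop:res}
After a shift of $Y$ by $O(N^{-15})$, there is a chart $\Psi_2(\vartheta,Y,z_\cA,\zeta)$ of radius $N^{-11}$, equal to $\Psi_1$ on $\{z_\cA=\zeta=0\}$, with the following properties. Up to negligible terms and terms $O(\zeta^2)$, the field contains only resonant monomials, and it reads
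\begin{align*}
\dot\vartheta&=\omega'+Y+O_2,\qquad\dot Y=O_3,\qquad\dot\zeta_\alpha=\ii\big(\lambda_\alpha(Y)+q_\alpha^{-1}O_2\big)\zeta_\alpha,\\
\dot z_b&=\ii\lambda_b(Y)z_b+\frac{\ii}{q_b}\sum_{l=1}^Lg_le^{-\ii\Phi_l}z_{\bar c_{l-1}}z_{c_l}+O_3',\\
\dot z_{c_l}&=\ii\lambda_{c_l}(Y)z_{c_l}+\frac{\ii}{q_{c_l}}\big(g_le^{\ii\Phi_l}z_bz_{c_{l-1}}+g_{l+1}e^{-\ii\Phi_{l+1}}z_{\bar b}z_{c_{l+1}}\big)+O_3'.
\end{align*}
Here $O_p=O(N^{22}|z_\cA|^p)$, $O_3'=O_3+|Y|O_2$ and $g_0=g_{L+1}=0$. Each occurrence of $g_l$ stands for a number
\[
\operatorname{sign}(t_{\cC_l})\,A^rG_l\sqrt{p_{c_{l-1}}p_{c_l}}\,(1+o(1)).
\]
The relations \eqref{res} hold at $Y=0$, and \eqref{grad} holds. Finally, $\partial_{z_a}\Psi_2=e_a+o(1)$ in $\ell^1$ on $\{z_\cA=\zeta=0\}$, for $a\in\cA\cup\bar\cA$.
\end{proposition}

\begin{proof}
\emph{Step 1: normal form.} We work on the half strip, at radius $N^{-10}$. The changes of variables made since Proposition \ref{prop:bnf} cost at most a factor $A^{-10}\le N$. By \eqref{left}, the field differs from its diagonal part at $Y=0$ by $O(N^{-9})$. We apply Lemma \ref{lem:av}, with $\gamma\asymp N^{-3}$, to the non-resonant monomials that contain a normal variable, are at most linear in $\zeta$, and have $|\ell|\le\log^2M$ and bounded degree and $|n|$. Lemma \ref{lem:nonres} allows this. On a fixed strip and at radius $N^{-11}$, the monomials of large degree or large $|n|$ are negligible.

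The frequencies change by $O(N^{-15}/q_\alpha)$. This preserves \eqref{grad}, and the stated shift of $Y$ restores \eqref{res}. The only nonzero elements of $\cR$ with $|v|\le3$ are the generators and their opposites, and $\dot Y$ has no quadratic term by reversibility. This gives the form of the equations.

For the last assertion, momentum conservation makes all components of $\partial_{z_a}$ of these transformations exponentially small in $N/M$, except those on modes of size $N$. On such modes the bounds in $\ell^1_1$, including Proposition \ref{prop:bnf}(ii), gain a factor $1/N$.

\emph{Step 2: the couplings.} Let $\cL'$ be defined like $\cL$, with $U',\omega',k'$. Let $\ii\tilde ge^{\ii\Phi_l}$ be the coefficient of $z_bz_{c_{l-1}}$ in $\dot z_{c_l}$. By \eqref{res}, the coefficient of $z_bz_{c_{l-1}}$ in \eqref{phys} gives
\[
\cL'(\lambda_{c_l},q_{c_l})\big(e^{-\ii\Phi_l}u_{bc_{l-1}}\big)-2\tilde g(\lambda_{c_l}+\omega'\cdot D)u_{c_l}+6e^{-\ii\Phi_l}U'u_bu_{c_{l-1}}=0
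\]
up to negligible terms. Pairing with $u_{c_l}$, we get
\[
\tilde g\,q_{c_l}(1+o(1))=3\av{U'u_bu_{c_{l-1}}\overline{u_{c_l}}\,e^{-\ii\Phi_l}}.
\]
The other two couplings of the triad involve the same real average. By Lemma \ref{lem:harm} and \eqref{X}, it remains to show that this average is $\av{U'e^{-\ii\Phi_l}}+o(A^r)$.

For a small fixed $\eta$ we use the algebra norm
\[
\|f\|_*=\sum_{\ell,n}|\hat f(\ell,n)|(\eta/A)^{\min(|n|,2r)} .
\]
By Proposition \ref{prop:bnf}(i), $\|U'-U\|_*\lesssim\eta$. For $a\in\cA$ write $u_a=\av{u_a}+u^\Lambda+u^\perp$, where $u^\Lambda$ collects the harmonics in $\{0\}\times(\Lambda\setminus0)$. Harmonics with $|\ell|>\log^2M$ or large $|n|$ are negligible, also in this norm. On the others, the constant coefficient part of $\cL'(\lambda_a,q_a)$ has symbol
\[
-2q_a\,(\ell,n)\cdot(\omega'-k')\,(1+o(1))+o(1).
\]
This is $\gtrsim N/M$ on the support of $u^\perp$, and $\gtrsim1$ on that of $u^\Lambda$ by \eqref{res}. Multiplication by $U^2-\av{U^2}$ sends $\ell=0$ to $\ell\ne0$. The equation for $u_a$ therefore gives
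\[
\|u^\perp\|_*\lesssim(M/N)\|u_a\|_*,\qquad\|u^\Lambda\|_*\lesssim\|u^\perp\|_*+\eta\|u_a\|_* .
\]
So $\|u_a\|_*=O(1)$ and $\|u^\perp\|_*=o(1)$. By parity $u^\Lambda$ contains no harmonic $\pm\mathbf 1_l$, so it has $|n|\ge2r$ and is $O(A^{2r})$. Since $\av{u_a}\to1$, the claim follows.
\end{proof}

\subsection{Dynamics of the resonant model}\label{sec:model}
Fix $\delta_1>0$ and put $\ta=\delta_1N^{-s}$ and $\varsigma=\ta A^r/N=\ta N^{-201}$. We rescale time by $\varsigma$ and set
\[
Y=\varsigma\widetilde Y,\qquad z_b=\ta\,\tb,\qquad z_{c_l}=\pm\ta\,p_{c_l}^{-1/2}e^{\ii(\Phi_1+\dots+\Phi_l)}\tc_l ,
\]
with signs that absorb those of the $t_{\cC_l}$. On $\zeta=0$, the resonant system of Proposition \ref{prop:res} does not depend on $\vartheta$ in these variables. It also commutes with the $\T^2$-action
\[
(\tb,\tc_l)\mapsto(e^{\ii\psi_1}\tb,e^{\ii(\psi_2+l\psi_1)}\tc_l).
\]
By \eqref{res}, its linear part at $Y=0$ is a rotation in this group, which we factor out. Since $s\ge500$, we have
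\begin{equation}\label{Yslow}
\widetilde Y'=O(\ta N^{424})=O(N^{-76}),
\end{equation}
and the other equations converge, on bounded complex sets, to
\begin{equation}\label{toy}
\tb'=\ii\sum_{l=1}^LG_l\bar\tc_{l-1}\tc_l,\qquad\tc_l'=\ii\big(-\delta^{(l)}\tc_l+G_l\tb\tc_{l-1}+G_{l+1}\bar\tb\tc_{l+1}\big).
\end{equation}
Here $\delta^{(l)}=(\mathbf 1_1+\dots+\mathbf 1_l)\cdot\widetilde Y$. We fix $\widetilde Y^0$ with $\delta^{(l)}=l$. Then \eqref{toy} is a classical version of the Tavis--Cummings model \cite{TC}. Put
\[
\mathsf S:=|\tb|^2+\sum_lp_{c_l}^{2s-1}|\tc_l|^2 .
\]

\begin{lemma}\label{lem:toy}
For $\delta^{(l)}=l$, the system \eqref{toy} has an analytic three-parameter family of solutions which are real at time zero, periodic modulo $\T^2$, and satisfy $\tb\tc_0\ne0$. Let $\Omega_1,\Omega_2$ be the mean angular velocities of $\tb,\tc_0$, and let $2\pi/\Omega_3$ be the period. One member of the family has the following properties.
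\begin{itemize}
\item[(i)] $\mathsf S(0)\le C_s$ and $\max\mathsf S\ge C_s^{-1}L^{2s-2}$, with $C_s$ independent of $L$.
\item[(ii)] $(\Omega_1,\Omega_2,\Omega_3)$ is a local coordinate system on the family.
\item[(iii)] The $2L-2$ Floquet exponents transverse to the family are $\pm\ii l\nu$, $2\le l\le L$, where $\nu/\Omega_3$ is irrational.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the three-wave system
\[
\tb'=\ii\bar f_0f_1,\qquad f_0'=\ii\bar\tb f_1,\qquad f_1'=\ii(\tb f_0-f_1).
\]
It conserves $\eta=|f_0|^2+|f_1|^2$ and $J_0=|\tb|^2+|f_1|^2$. For given $\tb(t)$, the equation for $\tc$ is the $L$-th symmetric power of the equation for $f$. Direct substitution shows that
\[
\tc_l=L^{-1/2}\eta^{(1-L)/2}\binom Ll^{1/2}f_0^{L-l}f_1^l
\]
turns every solution of the three-wave system into one of \eqref{toy}.

With $g=f_1e^{-\ii\arg\tb}$, the three-wave Hamiltonian is
\[
-|g|^2+2\sqrt{J_0-|g|^2}\,\operatorname{Re}(f_0\bar g).
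\]
Its quadratic part in $(f_0,g)$ has eigenvalues $e_\pm=-\frac12\pm\sqrt{J_0+1/4}$. It is diagonalized by the rotation of angle $\varphi\in(0,\pi/4)$ with $\tan2\varphi=2\sqrt{J_0}$. We take real data near $(\tb,f_0,f_1)=(1,\sqrt\eta,0)$, with $\eta$ small. They parametrize the nearby Liouville tori. In action variables the Hamiltonian is
\[
h=e_+J_++e_-J_-+h_2(J_+,J_-)+O(\eta^3),
\]
where $h_2$ is the average of $-J_0^{-1/2}|g|^2\operatorname{Re}(f_0\bar g)$ over the linear flow. One finds
\[
h_2(1,1)=-J_0^{-1/2}\sin\varphi\cos\varphi\cos2\varphi\ne0 .
\]
As $\eta\to0$, the Hessian determinant of $h$ in $(J_0,J_+,J_-)$ tends to $-2(e_+')^2h_2(1,1)\neq0$. Moreover $|f_1|^2/\eta$ oscillates between $0$ and $\sin^22\varphi=4/5$ in this limit. We fix $\eta$ small, independently of $L$. Then
\[
(\Omega_1,\Omega_2,\Omega_3)=(\partial_0h,\ L\partial_+h,\ \partial_+h-\partial_-h),
\]
and (ii) follows.

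The numbers $L|\tc_l|^2/\eta$ form a binomial distribution with mean $L|f_1|^2/\eta$. This mean exceeds $L/2$ at some time. Jensen's inequality gives the lower bound in (i), and the upper bound holds if $f_1(0)$ is small enough.

Finally, $f^\perp=e^{-\ii t}(-\bar f_1,\bar f_0)$ solves the same linear equation as $f$. The symmetric products $f^{L-l}(f^\perp)^l$ are mutually orthogonal solutions of the equation for $\tc$. The raising and lowering operators with coefficients $G_l$ send $f^L$ into the span of the products with $l=0,1$. So the products with $l\ge2$ do not affect $\tb'$ at first order, and they solve the linearized system. Modulo $\T^2$ their exponents are $\ii l\nu$, with $\nu=-(1+2\partial_+h+\partial_0h)$. By (ii), $\nu/\Omega_3$ is irrational on a dense set of tori.
\end{proof}

\begin{proposition}\label{prop:final}
There is a chart with angles $(\vartheta,\psi_1,\psi_2,\psi_3)$ and normal modes $\cJ'$, obtained from $\cJ$ by removing $\cC$, $b$, $c_0$, $c_1$ and their conjugates, in which the field is
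\begin{equation}\label{final}
(\omega^0+y)\cdot\partial_{(\vartheta,\psi)}+\ii\sum_{\alpha\in\cJ'}\lambda_\alpha(y)z_\alpha\partial_{z_\alpha}+P+\mathcal E .
\end{equation}
The angular components of $P$ are $O(z)$, the others are $O(z^2)$, and $\mathcal E$ is negligible. The strip is independent of $M$. For some $C$ independent of the orders of truncation, the radius is $N^{-C}$ and $\|P\|\le N^C$.

The torus $\{y=z=0\}$ lies in $\{\zeta=0\}$, and in the rescaled variables it converges to the orbit of Lemma \ref{lem:toy}. The frequencies of the \emph{model modes} $c_l,\bar c_l$ $(l\ge2)$ have gradients $O(1)$. The other $\lambda_\alpha$ satisfy \eqref{grad} with respect to $y_\vartheta$, and $\partial_{y_\psi}\lambda_\alpha=o(1)$.
\end{proposition}

\begin{proof}
Modulo $\vartheta$ and $\T^2$, the resonant system is an analytic reversible ODE in $(\widetilde Y,\tb,\tc)$, close to the limit above. A symmetric periodic orbit is one that meets the real subspace twice. The transverse multipliers in Lemma \ref{lem:toy}(iii) differ from $1$. So the implicit function theorem continues the symmetric periodic orbits to a family parametrized by $\widetilde Y(0)$, near $\widetilde Y^0$, and by the three parameters of the lemma. The transverse multipliers are simple, so by reality and reversibility they stay on the unit circle.

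Let $\psi_3$ be the normalized time along these orbits, measured from the real point. Take Floquet coordinates in the transverse directions. They can be chosen compatible with the symmetries, again by simplicity. Subtract from $\vartheta$, $\arg\tb$ and $\arg\tc_0$ their periodic parts along the orbits. This gives uniformly rotating angles $\vartheta,\psi_1,\psi_2$. Multiply the $l$-th Floquet coordinate by $e^{\ii(\psi_2+l\psi_1+\Phi_1+\dots+\Phi_l)}$, so that it has momentum $q_{c_l}$ and frequency $\lambda_{c_l}+O(\varsigma)$.

The coefficient of $\zeta_\alpha$ in $\dot\zeta_\alpha$ is periodic in $\psi_3$. By \eqref{Yslow} and \eqref{grad}, its oscillation is $O(\varsigma N^{-75}/q_\alpha)$. We remove the oscillation by multiplying $\zeta_\alpha$ by a factor $1+O(N^{-75}/q_\alpha)$.

By Lemma \ref{lem:toy}(ii), the frequency vector $\omega^0+y$ of the angles is a coordinate on the family, on a complex ball $|y|<c\varsigma$. On each orbit, $Y$ differs from its mean by $O(\varsigma N^{-76})$, and so does the frequency of $\vartheta$ minus $\omega'$. Cauchy's inequalities now give the gradient bounds. All the rescalings cost fixed powers of $N$.
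\end{proof}

\subsection{Approximation argument}\label{sec:kam}
We now replace the approximate torus by an exact one. The main point is that no Melnikov divisor is small throughout the family.

\begin{lemma}\label{lem:trans}
For large $M$, every Melnikov divisor of \eqref{final} satisfies $|\Delta(0)|\ge\varsigma/N$ or $|\nabla_y\Delta(0)|\ge1/2$.
\end{lemma}

\begin{proof}
This is clear for divisors without legs. Suppose that it fails along a sequence, for a harmonic $(\ell,n,h)\neq0$, $h\in\Z^3$, and legs $\alpha,\beta$. The gradient bounds give $\ell,h=O(1)$ and
\[
n_a=\varrho q_a+O(1)\quad(a\in\cC),\qquad\varrho:=-\varrho_\alpha-\varrho_\beta=O(1),
\]
where $\varrho_\alpha=0$ for model modes and null legs.

Suppose that $|\varrho|M\to\infty$. Then one leg has $q=o(M)$. In each direction the catalysts contribute $\sum n_aq_a\asymp\varrho M^2\gg M$; this is where the mode $*$ is used. The contribution of $h$ is $O(M)$ or of size $N$, so it cannot cancel this. But $|\Delta|\le1$ and zero momentum force the sum of the $q$ to be $O(1)$ in both directions, and the remaining leg can compensate only one of them. This is a contradiction.

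So we may assume that $(\ell,n,h)$ is constant. We count $h_1e_b+h_2e_{c_0}$, and the legs which are model modes, in a vector $v$. Up to $O(N^{-14})$, $\Delta$ is then a divisor \eqref{div} at $(0,I^0)$. By Lemma \ref{lem:div}(a), $\ell=0$.

Let $(n,v)\in\cR$. If no leg is a model mode, then $n=0$ and $h_1=h_2=0$. So $\partial_{y_{\psi_3}}\Delta=h_3+o(1)$ with $h_3\ne0$. If one leg is a model mode, zero momentum forces the other to be a model mode, or null with $q=0$. Then $\Delta=\varsigma(l\nu+h_3\Omega_3+o(1))$ for some integer $l$, with $(l,h_3)\ne0$. Both cases are impossible.

Let $(n,v)\notin\cR$. By Lemma \ref{lem:nonres} one leg is null. By Lemma \ref{lem:div}(b), $\Delta$ is then $n\cdot\mu+v\cdot\mu$, plus $\mu_\alpha$ if $\alpha$ is not a model mode. By \eqref{generic} and Lemma \ref{lem:tune} we have $n\in\Lambda$, so $n\cdot\mu+v\cdot\mu\asymp1/N$. Hence the term $\mu_\alpha$ is present and $q_\alpha\asymp N$. But then $\nabla\lambda_\alpha=o(1)$ by \eqref{grad}, and $|\nabla\Delta|\ge1-o(1)$.
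\end{proof}

What remains is a reversible version of the KAM scheme in \cite{Pos96}. We give the proof, since we need polynomial thresholds and a good chart at the end. In the statement, $\theta$ and $d$ refer to all the angles.

\begin{proposition}\label{prop:kam}
Given $d$ and $C\ge1$, there is $R$ such that the following holds for each $\sigma>0$ and all large $N$. Consider a chart on $D(\sigma,N^{-C})$ in which the field has the form \eqref{final}. Assume that
\[
|k|,\ \|P\|\le N^C,\qquad\|\mathcal E\|\le N^{-R},\qquad|q_\alpha\mu_\alpha(y)|\le N^C,\qquad q_\alpha\mu_\alpha(0)\ge N^{-C},
\]
and that $|\Delta(0)|+|\nabla\Delta(0)|\ge N^{-C}$ for every Melnikov divisor. Then there is a good chart whose torus is within $N^{-C}$ of $\theta\mapsto(\theta,0,0)$, on the strip of width $\sigma/4$.
\end{proposition}

\begin{proof}
Below, $C'$ denotes exponents depending only on $C$ and $d$. Replace $y$ by $\xi+y$, with $\xi$ in the cube $\Pi_0=[-N^{-5C},N^{-5C}]^d$. Norms now include the Lipschitz seminorm in $\xi$. At radius $\rho_0=N^{-R/2}$ the field is $\cN_0(\xi)+P_0$, with $\|P_0\|\le\varepsilon_0:=N^{-R/3}$ if $R$ is large.

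\emph{Measure estimate.} Consider frequencies, defined on a subset of $\Pi_0$, whose diagonal field is $2\varepsilon_0$-close to $\cN_0$. By Cauchy's inequalities and the hypothesis, each Melnikov divisor is either $\gtrsim N^{-C}$ everywhere, or has difference quotients $\gtrsim N^{-C}$ in a fixed direction. If a non-null leg has $|q|>(N|\ell|)^{C'}\gamma^{-1/2}$, the divisor is within $\gamma^{1/2}$ of one of the form $\ell\cdot\omega+h$. The other divisors number at most $(N|\ell|)^{C'}\gamma^{-1/2}$. Hence, for $0<\gamma<1$,
\begin{equation}\label{meas}
\operatorname{meas}\{\xi:\ |\Delta|<\gamma\text{ for some }\Delta\text{ with harmonic }\ell\}\le(N|\ell|)^{C'}\gamma^{1/2}.
\end{equation}

\emph{Iteration.} Put
\[
\varepsilon_{p+1}=\varepsilon_p^{6/5},\quad\rho_{p+1}=\varepsilon_p^{1/4}\rho_p,\quad\sigma_p=\tfrac\sigma2(1+2^{-p}),\quad K_p=2^{p+4}\sigma^{-1}|\log\varepsilon_p|.
\]
Suppose that the field is $\cN_p+P_p$ for $\xi\in\Pi_p$, with $\|P_p\|_{\sigma_p,\rho_p}\le\varepsilon_p$. Let $\Pi_{p+1}$ be the subset where all Melnikov divisors of $\cN_p$ with $|\ell|\le K_p$ have modulus at least $\varepsilon_p^{1/10}$.

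Call \emph{affine} the angular monomials of degree zero in $(y,z)$, and the other monomials of degree at most one. Among those with $\ell=0$, the terms $\partial_y$ and $y\,\partial_y$ are absent by reversibility. We add the terms $\partial_\theta$ and $z_\alpha\partial_{z_\alpha}$ to $\cN_p$. We remove the other affine monomials with $|\ell|\le K_p$ by one step of Lemma \ref{lem:av}. The generator $F_p$ is affine, with
\[
\|F_p\|\lesssim N^{C'}K_p\varepsilon_p^{4/5}\le\varepsilon_p^{3/4}.
\]
The new brackets and the affine Fourier tail are $O(2^p\varepsilon_p^{7/4})$, and passing to radius $\rho_{p+1}$ multiplies them by at most $\varepsilon_p^{-1/4}$. The same passage multiplies the non-affine part of $P_p$ by at most $\varepsilon_p^{1/4}$. So $\|P_{p+1}\|\le\varepsilon_{p+1}$.

By \eqref{meas}, $\bigcap\Pi_p$ has positive measure if $R$ is large. Applying \eqref{meas} to the limit frequencies, with $\gamma|\ell|^{-\tau}$ in place of $\gamma$ and $\tau$ large, we see that almost every $\xi$ in this set satisfies (G2). Fix one. Condition (G1) is preserved.

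\emph{The chart.} The norm of an affine field does not increase with the radius. So $F_p$ and $[\cN_p,F_p]$ have norm at most $\varepsilon_p^{3/4}$ also at radius $N^{-C}$. The transformations and the transformed fields therefore converge on $D(\sigma/2,N^{-C}/8)$. The limit transformation is $O(\varepsilon_0^{3/4})$-close to the identity, and the limit perturbation has no affine part.

The angular equation is now $\dot\theta=\omega+T_1(\theta)y+T_2(\theta)z+\dots$, with $\av{T_1}=\mathrm{Id}+o(1)$. By (G2), the flow of a field $(S_1(\theta)y+S_2(\theta)z)\cdot\partial_\theta$ removes $T_1-\av{T_1}$ and $T_2$ on a smaller domain. It fixes the torus and otherwise changes only terms of higher order. Finally we take $\av{T_1}y$ as the new $y$.
\end{proof}

\subsection{Conclusion of the proof}\label{sec:end}
By Proposition \ref{prop:final} and Lemma \ref{lem:trans}, the hypotheses of Proposition \ref{prop:kam} other than the bound on $\mathcal E$ hold for every large $C$, independently of the orders of truncation. Note that all corrections to $q_\alpha\mu_\alpha$ have been $o(1)$. We fix $C$, then $R$, then the orders of truncation. For large $M$ we obtain a good chart $\widetilde\Psi$.

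To estimate Sobolev norms we use translations. Let $F$ be an analytic map into $\ell^1$ commuting with them. If $\|F\|_{\ell^1}\le\eta$ on the complex translates $|\operatorname{Im}h|\le c/Q$ of a point, then $\sum e^{c|q_\alpha|/Q}|F_\alpha|\le2\eta$ at that point, and so $\|F\|_s\lesssim Q^s\eta$. We apply this three times.
\begin{itemize}
\item By Proposition \ref{prop:bnf}(i), $\Psi_2(\vartheta,Y,0,0)-\Psi(\theta,0,0)=O(A)$. Here $Q=M$, and $M^sA\to0$.
\item By Proposition \ref{prop:res}, for $z_\cA=O(\ta)$ we have
\[
\Psi_2(\vartheta,Y,z_\cA,0)-\Psi_2(\vartheta,Y,0,0)-z_\cA=o(\ta).
\]
Here $Q=N$, and $N^s\ta=\delta_1$.
\item The exact and the approximate torus differ by $O(N^{-s-1})$ in $\ell^1$, if $C$ was chosen large. Here $Q=N$.
\end{itemize}
Thus, in the norm $\|\cdot\|_s$, the points of the new torus have the form
\[
\Psi(\theta,0,0)+z_\cA+o(1).
\]
In the limit $M\to\infty$ we have $\|z_\cA\|_s^2\asymp\delta_1^2\,\mathsf S$, with constants depending only on $s$ and $m$.

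The point $\widetilde\Psi(0)$ corresponds to $\theta=0$ and to the real initial point of the orbit in Lemma \ref{lem:toy}. By part (i) of that lemma,
\begin{align*}
\|\widetilde\Psi(0)-\Psi(0)\|_s&\le C_{s,m}\,\delta_1+o(1),\\
\max\|\widetilde\Psi(\cdot,0,0)\|_s&\ge C_{s,m}^{-1}\,\delta_1L^{s-1}-\max\|\Psi(\cdot,0,0)\|_s-o(1).
\end{align*}
We choose $\delta_1=\delta/(2C_{s,m})$, then $L$ so large that the second bound exceeds $K+1$ in the limit, and finally $M$ large. This proves Theorem \ref{thm:step}, and with it Theorems \ref{thm:generic} and \ref{thm:main}.\qed

\end{document}
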